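\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm1}{Theorem~1}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Zilber--Pink for curves in $Y(1)^4$]{The Zilber--Pink conjecture for curves in $Y(1)^4$\\ that avoid the supersingular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

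\subjclass[2020]{Primary 11G18; Secondary 11G50, 14G35}

\begin{abstract}
Let $C\subset Y(1)^4$ be a curve over $\Qbar$ that lies in no proper special subvariety. We prove the Zilber--Pink conjecture for $C$, assuming that at one prime outside a finite set no point of $C$ has four supersingular coordinates. It follows that the conjecture holds whenever $C$ is not defined over a Galois $2$-extension of $\Q$. For every $C$ we show that if $\Phi_N(x_1,x_2)=\Phi_{N'}(x_3,x_4)=0$ at a non-CM point of $C$, then $NN'$ has a bounded number of prime factors.
\end{abstract}

\maketitle

\section{Introduction}
Let $Y(1)=\A^1$ be the $j$-line, and let $\Phi_N$ be the modular polynomial of level~$N$. A subvariety of $Y(1)^n$ is \emph{special} if it is a component of a locus defined by equations $\Phi_N(x_i,x_j)=0$ and equations $x_i=a$, with $a$ a singular modulus. Let $C\subset Y(1)^n$ be an irreducible curve over $\Qbar$ that lies in no proper special subvariety. The Zilber--Pink conjecture asserts that only finitely many points of $C$ lie on special subvarieties of codimension at least two. Two equations involve at most four coordinates, so the case $n=4$ implies all the others.

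Habegger and Pila \cite{HP12} prove the conjecture for asymmetric curves, those on which the non-constant coordinates have distinct degrees apart from at most one pair. For every $C$ they also treat the special subvarieties that have a constant coordinate. Daw and Orr \cite{DO} prove it when the closure of $C$ contains $(\infty,\ldots,\infty)$. Following partial results such as \cite{DOP}, Papas \cite{Papas} has recently settled the case $n=3$. What remains is to show that
\begin{equation}\label{twopairs}
\Phi_N(x_1,x_2)=\Phi_{N'}(x_3,x_4)=0
\end{equation}
has finitely many solutions on a curve in $Y(1)^4$, as $N$ and $N'$ vary.

We do this under a hypothesis at a single prime, with no condition on the degrees or the boundary of $C$. Call a point of $Y(1)^4(\Qbar_p)$ \emph{supersingular} if all four coordinates are integral and reduce to supersingular $j$-invariants.

\begin{theorem}\label{main}
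Let $C\subset Y(1)^4$ be an irreducible curve over $\Qbar$ that lies in no proper special subvariety. There is a finite set of primes $\Sigma$ with the following property. If $C(\Qbar_p)$ has no supersingular point, for some $p\notin\Sigma$ and some embedding $\Qbar\to\Qbar_p$, then the Zilber--Pink conjecture holds for $C$.
\end{theorem}

\noindent
In Corollary~\ref{cor} we verify the hypothesis for every curve that is not defined over a Galois $2$-extension of $\Q$, for example every curve whose field of definition has odd degree greater than one. This falls short of the full conjecture. We leave open the case of a curve over a $2$-extension, possibly $\Q$ itself, that has a supersingular point at every large prime. We expect that no such curve exists. Theorem~\ref{uncond} states what we prove with no hypothesis.

The works above rest on a lower bound for the degree of a solution of (\ref{twopairs}). We use such a bound only to show that $NN'$ has boundedly many prime factors. We then bound the degree from \emph{above}, by counting conjugates $p$-adically, and finish with a theorem of Cadoret and Tamagawa \cite{CT}.

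The first step uses period relations at a cusp, as in Bombieri \cite{Bombieri}, Andr\'e \cite{Andre} and Daw--Orr \cite{DO}, together with a form of Runge's method, as in Bilu--Parent \cite{BP}. Our relations involve three conjugate points at once, and Lemma~\ref{aux} supplies the three-variable estimate that this requires. The second step adapts Buium's use of Frobenius lifts modulo $p^2$ \cite{Buium}, which has also been applied to isogeny classes \cite{BuiumPoonen} and to curves in abelian varieties \cite{DP}.

\section{Bounding the number of prime factors}
Fix $C$ as in Theorem~\ref{main}, defined over a number field $K$. By \cite[Thm.~2]{HP12}, only finitely many solutions of (\ref{twopairs}) on $C$ have a CM coordinate. Let $\T$ be the set of all other solutions. A point $t\in\T$ determines its \emph{levels} $N$ and $N'$, and we put $d=[K(t):K]$. Conjugates are always taken over $K$; they have the same levels as $t$. We write $\hgt$ for the absolute logarithmic Weil height, $\Omega(n)$ for the number of prime factors of $n$ with multiplicity, and $\psi(n)=n\prod_{p|n}(1+p^{-1})$. Implied constants may depend on $C$.

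Suppose that $E$ and $E'$ are isogenous elliptic curves over a number field of degree $O(d)$, and let $n$ be the least degree of an isogeny. Then
\begin{equation}\label{isog}
n\ll d^3\bigl(1+\hgt(j(E))\bigr)^3,\qquad
\bigl|\hgt(j(E))-\hgt(j(E'))\bigr|\ll\log 2n,
\end{equation}
by \cite[Thm.~1.4]{GR} and \cite[Thm.~1.1]{Pazuki}.

We also recall that if two non-isotrivial elliptic families over a complex curve have projectively isomorphic monodromy, then their $j$-invariants satisfy a modular equation \cite[\S4.4]{Deligne}. By Goursat's lemma, the monodromy group attached to the $m$ non-constant coordinates of $C$ is therefore Zariski dense in $\SL_2^m$.

Our first lemma is the counting argument of \cite{HP12}.

\begin{lemma}\label{count}
For any $c,\kappa>0$, only finitely many $t\in\T$ have $\max(N,N')\le cd^\kappa$.
\end{lemma}
\begin{proof}
It suffices to show, for each $\varepsilon>0$, that $O(B^\varepsilon)$ points of $\T$ have both levels at most $B$. Applied to the conjugates of $t$, this bounds $d$, and hence the levels.

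Lift each such point to $\tau=(\tau_1,\ldots,\tau_4)$, with $\tau_i$ in the standard fundamental domain. Then $\tau_2=\gamma\tau_1$ and $\tau_4=\gamma'\tau_3$ for integer matrices with entries $O(B^{10})$, by \cite[Lemma~5.2]{HP12}. The set of all $(\gamma,\gamma',\tau)$, with real matrices, that satisfy these equations and $j(\tau)\in C$ is definable in $\R_{\rm an,exp}$. If our bound fails, then by \cite[Cor.~7.2]{HP16} this set contains a path on which $\tau$ is not constant and $(\gamma,\gamma')$ stays on an algebraic curve. Each of the two equations involves one of the $m$ non-constant coordinates, so on this path those coordinates lie in a variety of dimension at most $m-1$. The same then holds on a branch of $j^{-1}(C)$. This is impossible, because the Zariski closure of a branch is stable under monodromy.
\end{proof}

If a coordinate of $C$ is constant, say $x_1$, then (\ref{isog}) gives in turn $N\ll d^3$, $\hgt(t)\ll\log 2d$ and $N'\ll d^4$, so $\T$ is finite. We assume from now on that no coordinate is constant.

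Choose a smooth projective curve $\overline X$ covering the closure of $C$, on which the coordinates $j_1,\ldots,j_4$ are the invariants of Legendre curves $E_i\colon y^2=x(x-1)(x-\lambda_i)$. Let $X$ be the complement of the poles of the $j_i$. We enlarge $K$ so that these data and the poles are defined over it, and we replace $\T$ by its preimage in $X$. For $t\in\T$ put $h=1+\hgt(j_1(t))$. We have $1+\hgt(j_i(t))\asymp h$ for every $i$.

Let $\Sigma$ be a finite set of primes containing $2$, $3$ and the primes ramified in $K$. We take it so large that, away from $\Sigma$, the curve $\overline X$ has good reduction, each $\lambda_i$ reduces to a separable map of the same degree, and the points of $\overline X\setminus X$ remain distinct.

The rest of this section concerns only the pair $E_1,E_2$. Cohen \cite{Cohen} shows that the coefficients of $\Phi_N$ have height $O(\psi(N)\log 2N)$. Taking the resultant of $\Phi_N$ with the equation relating $j_1$ and $j_2$, we obtain
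\begin{equation}\label{bezout}
h\ll N^2.
\end{equation}

Call an irreducible curve $Z\subset X\times X$ \emph{symmetric} if it dominates both factors, and the pullbacks of $E_1,E_2$ by one projection are geometrically isogenous, in some order, to their pullbacks by the other.

\begin{lemma}\label{symmetric}
There are only finitely many symmetric curves.
\end{lemma}
\begin{proof}
Let $m$ and $n$ be the degrees of the two cyclic isogenies on $Z$. By strong approximation \cite{Nori}, the closure of the monodromy group of $E_1\times E_2$ has finite index in $\SL_2(\widehat\Z)^2$. Fix a very general $t\in X(\C)$, and consider the grid of pairs $(a,b)$ with $\Phi_m(j_1(t),a)=\Phi_n(j_2(t),b)=0$. Analytic continuation along $Z$ shows that $\gg\psi(m)\psi(n)$ of these pairs lie on the plane curve $(j_1,j_2)(X)$, or on its mirror image. This curve contains $O(\min(\psi(m),\psi(n)))$ points of the grid. Hence $m$ and $n$ are bounded.
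\end{proof}

We can now show that a point of large height has few conjugates near the cusps. For a place $v$ of $K$, let $\C_v$ be the completed algebraic closure of $K_v$.

\begin{lemma}\label{cusp}
For each place $v$ of $K$ there are $c,\kappa,\delta>0$ with the following property. If $t\in\T$ has $h\ge cd^\kappa$, then at most $c$ of its conjugates in $X(\C_v)$ satisfy $\log|j_1|_v>h^{1-\delta}$.
\end{lemma}
\begin{proof}
It suffices to count the conjugates near one pole $t_0$ of $j_1$. After changing Legendre parameters, we may assume that $\lambda_1(t_0)=0$ and $\lambda_2(t_0)\ne1,\infty$. Choose $x\in K(X)$ with only simple zeros, one at $t_0$ and the others in $X$.

Let $\HH_i=H^1_{\rm dR}(E_i/X)$, with the basis of Lemma~\ref{velu} for the short Weierstrass form of $E_i$. The cup product is constant in this basis, and the Gauss--Manin connection has at most a logarithmic pole at $t_0$. For $i=1,2$, choose a nonzero horizontal section $\varpi_i$ with coordinates in $K[[x]]$. If $t_0$ is a pole of $j_i$, this section is unique up to a scalar and comes from ${}_2F_1(\frac12,\frac12;1;\lambda_i)$. In either case it converges near $0$ at every place.

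Let $f_1,\ldots,f_4$ be the coordinates of $\varpi_1\otimes\varpi_2$. The functions regular at all zeros of $x$ form a finitely generated $K[x]_{(x)}$-module, stable under $d/dx$. Multiplying the $f_k$ by generators of this module, we extend $(f_1,\ldots,f_4)$ to a solution of a system of the form (\ref{system}) in the appendix.

Let $S(x_1,x_2)$ be the product of $x_1x_2$ and the equations of the images of the symmetric curves under $(x,x)$. We check hypothesis (I) of the appendix. A branch $\beta$ as in (I) lifts to a curve in $X^3$. Pass to a cover on which the functions $\alpha_{ik}$ are defined, and let $U_1,U_2,U_3$ be the three pullbacks of the local system of $\HH_1\otimes\HH_2$. They are irreducible. If $U_1\cong U_i$ with $i\ne1$, then taking exterior squares matches the symmetric squares of $\HH_1$ and $\HH_2$ on the two sides. The corresponding curve in $X\times X$ is then symmetric, contrary to $S(\beta_1,\beta_i)\ne0$. So $U_1$ is an isotypic component of $U_1\oplus U_2\oplus U_3$. It therefore lies in the subsystem generated by the section with coordinates $f_k(\beta_i)$. The covector $(\alpha_{ik})$ kills this subsystem, so all $\alpha_{1k}$ vanish, as required.

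Now let $t'$ be a conjugate of $t$ near $t_0$, put $\xi=x(t')$, and let $\phi\colon E_{2,t'}\to E_{1,t'}$ be a cyclic isogeny of degree $N$. It is unique up to sign, hence defined over a quadratic extension of $K(t')$. Consider
$$
w(t')=\bigl\langle\phi^*\varpi_1(\xi),\varpi_2(\xi)\bigr\rangle=\sum_{k=1}^4a_kf_k(\xi).
$$
By Lemma~\ref{velu}, the nonzero vector $(a_k)$ has height $O(h+\log N)$. We claim that $w(t')$ is the image of a vector of size $O(N)$ under a fixed homomorphism $\Z^2\to\C_v$.

Suppose that $v$ is archimedean. Then $\varpi_1$ is a fixed multiple of the integral class dual to the vanishing cycle. This class has bounded Hodge norm, and $\phi^*$ sends it to an integral class of norm $O(\sqrt N)$. If $j_2(t_0)$ is finite, then the lattice $H^1(E_2,\Z)$ is constant near $t_0$, and the claim follows. Otherwise $\varpi_2$ is also a fixed multiple of an integral class of bounded norm, and it follows again.

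Suppose that $v$ is finite. Then both $E_{i,t'}$ are Tate curves, so $|j_2|_v>1$ near~$t_0$. Let $\varpi_i^{\rm T}$ be the class dual to the functional that takes the residue of a differential of the second kind along an annulus in $\mathbf G_m$. It is horizontal \cite[App.~1]{Katz73}, and $\varpi_1$ is a fixed multiple of $\varpi_1^{\rm T}$. Since $\phi$ lifts to a power map on $\mathbf G_m$, we have $\phi^*\varpi_1^{\rm T}=\pm n\varpi_2^{\rm T}$ with $n\mid N$. The pairing $\langle\varpi_2^{\rm T},\varpi_2\rangle$ is constant, so the claim holds here too.

Finally, suppose that more than a suitable constant number of conjugates near $t_0$ have $\log|j_1|_v>h^{1-\delta}$. We can then choose three of them, $t_1,t_2,t_3$, whose parameters satisfy $S(\xi_i,\xi_j)\ne0$ for all $i\ne j$. By the claim, $\sum m_iw(t_i)=0$ for some integers $m_i\ll N^2$, and after renumbering, $m_1\ne0$. We apply Lemma~\ref{aux} to this relation. The field has degree $O(d^3)$, and (\ref{isog}) allows us to take $H\ll h$. This gives $h^{1-\delta}\ll d^3h^{1-\delta_0}$. With $\delta=\delta_0/2$ and $\kappa=6/\delta_0$, this is false once $c$ is large.
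\end{proof}

All the curves through which the isogeny factors have nearly the same height. By Lemma~\ref{cusp} only a few places are available to carry that height, and this limits the number of such curves.

\begin{lemma}\label{omega}
There are $c,\kappa>0$ such that $\Omega(N)\le c$ for every $t\in\T$ with $h\ge cd^\kappa$.
\end{lemma}
\begin{proof}
For $n\mid N$, let $E^{(n)}$ be the quotient of $E_{1,t}$ by the subgroup of order $n$ in the kernel of the cyclic isogeny to $E_{2,t}$. Its invariant $j^{(n)}$ lies in $K(t)$. We write heights as sums over pairs consisting of a place $v$ of $K$ and a conjugate of $t$ in $X(\C_v)$, each with weight $[K_v:\Q_v]/(d[K:\Q])$.

Consider a pair at which $E_{1,t}=\C_v^*/q^\Z$, where $q$ is the Tate parameter or comes from the standard fundamental domain. Let $a$ be the number of roots of unity in the kernel. Then $E^{(n)}$ has a parameter $q_n$ with
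\begin{equation}\label{qn}
\log|q_n|=\frac{\gcd(n,a)^2}{n}\log|q|.
\end{equation}
At every pair we have $\log^+|j^{(n)}|\le n\log^+|j_1|+O(n)$, with no error term at finite places.

Let $V$ consist of the archimedean places and the places above $\Sigma$. If $v\notin V$ and $|j_1|_v>1$, then $|j_2|_v>1$, so the conjugate reduces to a common pole of $j_1$ and $j_2$. If the pole has orders $e_1$ and $e_2$, then (\ref{qn}) gives $a^2=Ne_2/e_1$. Thus $a\gg\sqrt N$ depends only on the pole, and $\log|j^{(a)}|=a\log|j_1|$. By (\ref{isog}) and (\ref{bezout}), the places outside $V$ therefore contribute $O((h+\log N)/\sqrt N)=O(h^{3/4})$ to $\hgt(j_1(t))$.

Take $\delta\le1/4$ and $\kappa\ge1$ valid in Lemma~\ref{cusp} for every $v\in V$. There are $r=O(1)$ pairs with $v\in V$ and $\log|j_1|_v>h^{1-\delta}$. Let $\mu_1,\ldots,\mu_r$ be the fractions of $\hgt(j_1(t))$ that they contribute, and let $a_1,\ldots,a_r$ be their values of $a$. All other pairs together contribute $O(nh^{1-\delta})$ to $\hgt(j^{(n)})$. So for $n\mid N$ with $n\le h^{\delta/2}$, (\ref{isog}) and (\ref{qn}) give
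$$
\sum_{i=1}^r\mu_i\gcd(n,a_i)^2=n+O(n^2h^{-\delta}).
$$
Let $M(e)$ be the sum of the $\mu_i$ for which $e\mid a_i$. Since $m^2=\sum_{e|m}\varphi(e)\psi(e)$, the left side equals $\sum_{e|n}\varphi(e)\psi(e)M(e)$. M\"obius inversion yields
$$
M(n)=1/\psi(n)+O(h^{-\delta})\qquad(n\mid N,\ n\le h^{\delta/2}).
$$
For large $h$, the set $\{i:n\mid a_i\}$ therefore shrinks strictly along any chain of divisors in this range. Hence every divisor $n\le h^{\delta/2}$ of $N$ has $\Omega(n)\le r$. It follows that all but $r$ of the prime factors of $N$ exceed $h^{\delta/(2r+2)}$. As $N\ll h^6$ by (\ref{isog}), the lemma follows.
\end{proof}

\section{Counting conjugates}
Fix $p\notin\Sigma$ and an embedding $\Qbar\to\Qbar_p$. Let $k=\overline\F_p$, let $W$ be its ring of Witt vectors, with Frobenius $\sigma$, and regard $\overline X$ as a smooth curve over $W$. Let $A_i$ be the Hasse invariant of $E_i$ on $X_k$. Up to sign it is $H_p(\lambda_i)$, where $H_p$ has $(p-1)/2$ simple roots and satisfies the Legendre differential equation modulo $p$ \cite{Igusa}.

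Let $W[[s]]$ be the completed local ring at a point where $E_i$ is ordinary. A generator of the $p$-adic Tate module of the reduction determines a Serre--Tate parameter $q_i\in1+(p,s)$. We need the following facts from \cite[\S\S2--4]{Katz81}.
\begin{enumerate}
\item[(a)] An isogeny of degree $N$ between the reductions of $E_i$ and $E_j$ determines $a',b'\in\Z_p$ with $a'b'=N$. It lifts to a point $t$ of the residue disc if and only if $q_i(t)^{a'}=q_j(t)^{b'}$.
\item[(b)] Modulo $p$, the form $\dlog q_i$ is the germ of an algebraic form $\theta_i$ on the Igusa cover $y_i^{p-1}=A_i$. It is $y_i^2$ times a nonzero form on $X_k$.
\item[(c)] The quotient by the canonical subgroup defines a $\sigma$-linear lift $F_i$ of absolute Frobenius on any formal scheme \'etale over the ordinary locus of the $\lambda_i$-line. It satisfies $F_i(q_i)=q_i^p$.
\end{enumerate}
Let $Y$ be a connected component of the fibre product of the four Igusa covers.

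\begin{lemma}\label{independent}
If $p$ is large, then $\theta_1,\ldots,\theta_4$ are linearly independent over $\F_p$ on $Y$.
\end{lemma}
\begin{proof}
The Galois group of $Y$ over $X_k$ acts on each $\theta_i$ through a character. It suffices to show that these characters are distinct. If two agree, then $(A_i/A_j)^2$ is a $(p-1)$th power in $k(X)$. Away from the poles of $\lambda_i$ and $\lambda_j$, the orders of $A_i/A_j$ are bounded independently of $p$. For large $p$ they must all be zero.

Fix a nonzero derivation $\partial$ of $K(X)$ over $K$. If $G$ solves the Legendre equation, then the logarithmic derivative $\rho$ of $G(\lambda_i)\bigl(\lambda_i(1-\lambda_i)/\partial\lambda_i\bigr)^{1/2}$ satisfies $\partial\rho+\rho^2=Q_i$, for a fixed $Q_i\in K(X)$. We have $Q_i\ne Q_j$, since otherwise $E_i$ and $E_j$ would have the same projective monodromy. For large $p$ the reductions of $Q_i$ and $Q_j$ also differ.

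Taking $G=H_p$, we obtain solutions $\rho_i,\rho_j\in k(X)$. By the first paragraph, $g=\rho_i-\rho_j$ has degree bounded independently of $p$. Subtracting the two equations gives
$$
\partial g+g^2+2g\rho_j=Q_i-Q_j.
$$
Thus $g\ne0$, and $\rho_j$ has bounded degree. But $\rho_j$ has at least $(p-1)/2-O(1)$ poles, at the zeros of $A_j$. This is a contradiction for large $p$.
\end{proof}

We add to $\Sigma$ the primes at which Lemma~\ref{independent} fails for some embedding. For $(a,b)\in\Z_p^2$ not divisible by $p$, we put
$$
u=q_1^aq_2^{-b},\qquad\theta=a\theta_1-b\theta_2,
$$
so that $\dlog u\equiv\theta\ne0$ modulo $p$. We define $u'$ and $\theta'$ in the same way from $E_3$ and $E_4$. There are only finitely many forms $\theta$ and $\theta'$. By (a), if $t\in\T$ reduces to a point where $E_1$ and $E_2$ are ordinary, then
\begin{equation}\label{zeta}
u(t)^{p^e}=1
\end{equation}
for some $u$ and some $e\le\Omega(N)$. The same applies to $u'$.

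\begin{lemma}\label{classes}
The points of $\T$ lie in finitely many residue discs of $\overline X$.
\end{lemma}
\begin{proof}
We may discard the finitely many discs where some $E_i$ is not ordinary, some $\lambda_i$ is ramified, or some $\theta$ or $\theta'$ vanishes. Over the remaining open set, $Y$ is \'etale and lifts to a formal scheme carrying all four $F_i$. Lift $t\in\T$ to this scheme, let $x\in Y(k)$ be its reduction, and choose $u,u'$ as in (\ref{zeta}). Then $u-1$ and $u'-1$ are both coordinates on the disc of $x$, and $\zeta=u(t)$ and $\zeta'=u'(t)$ are $p$-power roots of unity. We may assume that $\theta$ and $\theta'$ are fixed. By Lemma~\ref{independent}, the function $r=\theta'/\theta$ is not an element of $\F_p$.

Each of $\zeta$ and $\zeta'$ generates the ring of definition of $t$ over $W$, so they have the same order, and $\zeta'=\zeta^m$ for some $m$. Suppose that $\zeta\ne1$. We have $u'-1\equiv r(x)(u-1)$ modulo $(p,(u-1)^2)$, and $(\zeta-1)^2$ divides $p$. Evaluating at $t$ gives $r(x)=m$ in $k$. Only finitely many $x$ have $r(x)\in\F_p$.

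Now suppose that $\zeta=\zeta'=1$, so that $t$ is a $W$-point. Two lifts of Frobenius modulo $p^2$ differ by $pD$, where $D$ is a derivation along Frobenius. Such a $D$ pairs with forms by $\langle D,f\,dg\rangle=f^pD(g)$, and it is determined by its value on $\theta$, which may be any regular function. Write $F_1=F_2+pD_{12}$, and define an algebraic lift $F$ modulo $p^2$ by
$$
F=F_1+pD,\qquad\langle D,\theta\rangle=b\langle D_{12},\theta_2\rangle.
$$
It depends only on $\theta$. By (c), on each residue disc we have
$$
F(u)\equiv u^p\bigl(1+p\langle D,\theta\rangle-pb\langle D_{12},\theta_2\rangle\bigr)\equiv u^p\pmod{p^2}.
$$
View $t$ as a homomorphism $W[[u-1]]\to W$. The $\sigma$-linear maps $t\circ F$ and $\sigma\circ t$ both send $u$ to $1$ modulo $p^2$, so they agree modulo $p^2$. The same holds for the lift $F'$ built from $\theta'$. Hence the derivation $(F-F')/p$ vanishes at $x$.

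This leaves finitely many $x$ unless $F=F'$. In that case the Frobenius-linear operator $p^{-1}F^*$ on forms modulo $p$ fixes both $\theta=\dlog u$ and $\theta'=\dlog u'$. This forces $r^p=r$, which we have excluded.
\end{proof}

Within a disc that is not supersingular, the possible isogenies lie in a lattice of rank at most two. This makes them easy to count.

\begin{lemma}\label{discs}
For each $B$ there is a constant $c(p,B)$ with the following property. If $\Omega(NN')\le B$, then at most $c(p,B)$ points of $\T$ with levels $N,N'$ are not supersingular.
\end{lemma}
\begin{proof}
By Lemma~\ref{classes} we may work in one residue disc. At a point of $\T$ that is not supersingular, one of the two pairs, say $E_1,E_2$, is either ordinary or potentially multiplicative.

In the ordinary case, composition with a fixed isogeny embeds the group of homomorphisms between the two reductions in an imaginary quadratic order. So the number of isogenies of degree $N$ is at most a constant times the number of divisors of $N$, which is at most $2^B$. Each isogeny gives one equation (\ref{zeta}), with $e\le B$. By Weierstrass preparation, the number of its solutions in the disc is at most $p^e$ times the order of $u-1$ modulo $p$. That order is at most $1+\ord\theta$, and there are finitely many $\theta$.

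In the multiplicative case the disc is centred at a common pole of $j_1$ and $j_2$. The Tate parameters $q_i$ are $s^{e_i}$ times units of $W[[s]]$. At our point we have $q_1^a=q_2^b$ with $ab=N$, and comparing valuations gives $ae_1=be_2$. Thus $(a,b)=m(a_0,b_0)$ with $(a_0,b_0)$ fixed, and the unit $u_0=q_1^{a_0}q_2^{-b_0}$ takes a value $\zeta$ with $\zeta^m=1$. The reduction of $\zeta$ is fixed, and the $p$-part of its order is at most $p^B$, so $\zeta$ lies in a fixed finite set. No series $u_0-\zeta$ is identically zero, since $j_1$ and $j_2$ satisfy no modular equation. By Weierstrass preparation each has finitely many zeros in the disc.
\end{proof}

\begin{theorem}\label{uncond}
Let $C\subset Y(1)^4$ be any irreducible curve over $\Qbar$ that lies in no proper special subvariety. Then $\Omega(NN')$ is bounded on $\T$. For each $p\notin\Sigma$ and each embedding $\Qbar\to\Qbar_p$, the number of conjugates of $t\in\T$ that are not supersingular is bounded independently of $t$.
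\end{theorem}
\begin{proof}
By (\ref{isog}) and Lemma~\ref{count}, only finitely many $t\in\T$ have $h<cd^\kappa$. For the others we apply Lemma~\ref{omega} to both pairs. This proves the first assertion, and the second then follows from Lemma~\ref{discs}.
\end{proof}

\begin{thm1}
If $C(\Qbar_p)$ has no supersingular point, for some $p\notin\Sigma$ and some embedding $\Qbar\to\Qbar_p$, then the Zilber--Pink conjecture holds for $C$.
\end{thm1}
\begin{proof}
By Theorem~\ref{uncond}, the degree $d$ is bounded on $\T$. Consider the representation of $\pi_1(X)$ on the $\ell$-adic Tate module of $E_1\times E_2$. Its geometric image has Lie algebra $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, which is perfect. Under this condition, \cite[Thm.~1.1]{CT} states that the image of Galois is open in the full image at all but finitely many points of bounded degree. It is not open at a point where $E_1$ and $E_2$ are isogenous. Hence $\T$ is finite.

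We take $\Sigma$ large enough that this applies to all three ways of pairing the coordinates. Any other special subvariety of codimension at least two either has a constant coordinate or makes three coordinates isogenous. These meet $C$ in finitely many points in total, by \cite[Thm.~2]{HP12} and by the case $n=3$ of the conjecture \cite{Papas}. This is our only use of \cite{Papas}.
\end{proof}

\begin{corollary}\label{cor}
The Zilber--Pink conjecture holds for every curve in $Y(1)^4$ over $\Qbar$ that is not defined over a Galois extension of $\Q$ of $2$-power degree.
\end{corollary}
\begin{proof}
Let $Z$ be the finite set of points of $C$ that lie on another $\Q$-conjugate of~$C$. For each $z\in Z$, choose an elliptic curve $E_z$ whose invariant is the first coordinate of $z$. Let $L$ be a Galois number field over which $C$, the points $z$, the curves $E_z$ and their $3$-torsion points are all defined.

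The group $\operatorname{Gal}(L/\Q)$ does not act on the conjugates of $C$ through a $2$-group. So it contains an element $\sigma$ of odd order $f$ with $\sigma C\ne C$, and then $\sigma^2C\ne C$. By Chebotarev's theorem there are primes $v$ of $L$, with arbitrarily large residue characteristic $p$, whose Frobenius is $\sigma$.

Suppose that $C$ has a supersingular point at $v$. Its reduction has coordinates in $\F_{p^2}$, so it lies on the reductions of both $C$ and $\sigma^2C$. For large $p$ it is therefore the reduction of some $z\in Z$, and $E_z$ has good supersingular reduction over $\F_{p^f}$. Since $f$ is odd and $p\ge5$, the trace of Frobenius is zero. But Frobenius acts trivially on $E_z[3]$, so its trace is $2$ modulo $3$. This contradiction shows that Theorem~\ref{main} applies.
\end{proof}

A curve over $\F_p$ has about $p$ points over $\F_p$ and $p^2$ over $\F_{p^2}$. A random point of $Y(1)^4$ over these fields is supersingular with probability about $p^{-2}$ and $p^{-4}$ respectively. The finitely many CM points of $C$ are ordinary at the primes that split in all their CM fields. This heuristic suggests the following statement, which by Theorem~\ref{main} would complete the proof of the conjecture for curves in $Y(1)^n$ over $\Qbar$.

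\begin{conjecture}
For every $C$ as in Theorem~\ref{main}, there are infinitely many primes at which $C$ has no supersingular point.
\end{conjecture}

\section{Appendix}
This appendix contains the Diophantine estimates used in Lemma~\ref{cusp}.

\begin{lemma}\label{velu}
Let $\phi$ be an isogeny of degree $N$ from $y^2=x^3+Ax+B$ to $y^2=x^3+A'x+B'$, over $\Qbar$. In the bases $dx/y$, $x\,dx/y$ of de Rham cohomology, the matrix of $\phi^*$ has height $O(1+\hgt(A,B,A',B')+\log N)$.
\end{lemma}
\begin{proof}
Let $x_P$ run over the abscissas of the nonzero points of the kernel. At a finite place, the division polynomial gives $|N^2x_P|\le\max(1,|A|,|B|)$. At a complex place, let $\ell$ be the length of a shortest period. Then $\ell^{-2}\ll\max(1,|A|,|B|)$, and $P$ is at distance at least $\ell/N$ from the lattice, so $|x_P|\ll N^2\ell^{-2}$. The tuple $(x_P)$ thus has height within the stated bound.

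By V\'elu's formulas \cite{Velu}, the normalized quotient has coefficients
$$
A^*=A-5\sum(3x_P^2+A),\qquad B^*=B-7\sum(5x_P^3+3Ax_P+2B).
$$
Since translations act trivially on cohomology, its basis pulls back to $dx/y$ and $Nx\,dx/y-(\sum x_P)\,dx/y$. The isomorphism from this quotient to the target has matrix $\operatorname{diag}(u^{-1},u)$, where $u^{12}$ is the ratio of the discriminants.
\end{proof}

For the rest of the appendix, let $f=(f_1,\ldots,f_m)\in K[[x]]^m$, with $m\ge4$, satisfy
\begin{equation}\label{system}
xq(x)f'=A(x)f,\qquad q\in K[x],\quad q(0)\ne0,\quad A\in M_m(K[x]).
\end{equation}
The resulting recurrence shows that the coefficients of $f$ up to order $T$ have height $O(T^2)$. The letter $c$ denotes constants that depend only on the fixed data, and may change from line to line. A \emph{branch} is a primitive parametrization $\beta\in(s\Qbar[[s]])^3$ of a branch at the origin of an algebraic curve in $\A^3$. We begin with a zero estimate of Shidlovskii's type.

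\begin{lemma}\label{zero}
Let $D\ge2$, and let $\beta$ be a branch of an irreducible curve of degree at most $D$, with every $\beta_i\ne0$. Let $P$ be a polynomial of degree at most $D$ in the $x_i$ and the $f_k(x_i)$. If $P(\beta)\ne0$, then $\ord_sP(\beta)\le D^c$.
\end{lemma}
\begin{proof}
Let $g$ be the column of the $M\le D^c$ monomials of degree at most $D$ in the $f_k(x_i)$, and write $P=p_0g$ with $p_0$ a row of polynomials in $x$. Put $\vartheta=s\,d/ds$. Along $\beta$ we have $\vartheta g=Bg$, where $B$ has entries in $\Qbar[[s]]$. Since $\ord\beta_i\le D$, the entries of $B(0)$ are $O(D^2)$ in a fixed complex embedding, so its eigenvalues are at most $D^c$.

The equations of the projections to the $(x_1,x_2)$- and $(x_1,x_3)$-planes give a polynomial vector field of degree $O(D)$ that is tangent to the curve and nonzero on it. Multiply it by $\prod x_iq(x_i)$ and call the result $\partial$. Along $\beta$ we have $\partial=w\vartheta$ with $0\ne w\in\Qbar[[s]]$. Also $\partial^iP=p_ig$, where $p_i$ is a row of polynomials of degree $O((i+1)D)$.

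Restrict the $p_i$ to $\beta$, and let $n$ be maximal with $p_0,\ldots,p_{n-1}$ independent over $\Qbar((s))$. Their span is stable under $p\mapsto\vartheta p+pB$. Let the rows of $E$ be a basis of its intersection with $\Qbar[[s]]^M$. Then $\vartheta E+EB=\widetilde BE$ with $\widetilde B$ integral. As $E(0)$ has rank $n$, the eigenvalues of $\widetilde B(0)$ are among those of $B(0)$. The nonzero vector $Eg$ satisfies $\vartheta(Eg)=\widetilde BEg$, so its order is one of these eigenvalues, and is at most $D^c$.

Write $(p_i)_{i<n}=\Theta E$. Then $\det\Theta$ divides every maximal minor of $(p_i)_{i<n}$. One of these minors is a polynomial of degree at most $D^c$ that does not vanish on the curve, so $\ord\det\Theta\le D^c$ by B\'ezout's theorem. Finally, every entry of $\Theta Eg=(\partial^iP)_{i<n}$ has order at least $\ord P$. Multiplying by the adjugate of $\Theta$ gives $\ord P\le\ord\det\Theta+\ord Eg$.
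\end{proof}

Let $S\in\Qbar[x_1,x_2]$ be a nonzero multiple of $x_1x_2$, and put $S^*=S(x_1,x_2)S(x_1,x_3)$. We make the following hypothesis, in which $1\le i\le3$ and $1\le k\le4$.
\begin{enumerate}
\item[(I)] If $\beta$ is a branch with $S^*(\beta)\ne0$, and $\sum\alpha_{ik}f_k(\beta_i)=0$ for Puiseux series $\alpha_{ik}$ algebraic over $\Qbar(\beta)$, then $\alpha_{1k}=0$ for all $k$.
\end{enumerate}

\begin{lemma}\label{aux}
Assume {\rm(I)}, and let $f$ converge near $0$ in $\C_v$. There is a $\delta_0>0$ with the following property. Let $\xi=(\xi_i)$ and $a=(a_{ik})$ have coordinates in an extension of $K$ inside $\C_v$, of degree $d_0$ over $\Q$, and let $H\ge1+\hgt(\xi,a)$. Suppose that $S^*(\xi)\ne0$, that some $a_{1k}\ne0$, and that $\sum a_{ik}f_k(\xi_i)=0$. Then
$$
-\log\max_i|\xi_i|_v\le cd_0H^{1-\delta_0}.
$$
\end{lemma}
\begin{proof}
We may assume that $|\xi|_v=\max|\xi_i|_v$ is small, and that one of the $a_{1k}$ equals~$1$. Introduce variables $u_1,\ldots,u_{11}$ for the other entries of $a$. The relation becomes $F(P)=0$, where $F\in K[u][[x_1,x_2,x_3]]$ is linear in $u$ and $P=(\xi,a)\in\A^{14}$.

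\emph{Choice of independent variables.} The \emph{size} of a polynomial over $\Qbar$ is the maximum of its degree and the height of its coefficient vector. For $D\ge2$, build a set $I(D)$ by going through $x_1,x_2,x_3,u_1,\ldots,u_{11}$ in order. We admit a variable if no nonzero polynomial of size at most $D$, in it and the variables already admitted, vanishes at $P$. As $D$ grows, the indicator vector of $I(D)$ can only decrease lexicographically.

Let $\kappa$ be a large constant, on which the constants $c$ below do not depend. Among the numbers $(2H^{\delta_0})^{\kappa^n}$ with $0\le n\le2^{14}$ there is a $D$ with $I(D)=I(D^\kappa)$. Call this set $I$. For small $\delta_0$ we have $D^\kappa\ll H^{1/2}$. No nonzero polynomial of size at most $D^\kappa$ in the variables of $I$ vanishes at $P$. For each variable $y\notin I$ there is a polynomial $A_y$ vanishing at $P$, which involves $y$ and otherwise only earlier variables from $I$. After passing to a factor, we may take $A_y$ irreducible and of size at most $D^c$.

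If $x_1\notin I$, then $\hgt(\xi_1)\le2D$ and the lemma follows. So let $x_1\in I$, and let $l$ be the number of $x_i$ in $I$. We choose linear forms $z=(z_1,\ldots,z_l)$ in $x$ as follows. If $l=1$ or $l=3$, they are the $x_i\in I$. If $l=2$ and $x_j\notin I$, they are the $x_i-c_ix_j$ for $i\ne j$, with integers $0\le c_i\le D$ chosen so that $A_{x_j}$ is, up to a scalar, monic in $x_j$ over $\Qbar[z]$. By Weierstrass preparation, the ring
$$
\mathcal O=\Qbar[[x_1,x_2,x_3]]/(A_{x_j}:x_j\notin I)
$$
is free over $\Qbar[[z]]$, of rank at most $D^2$. When $l=1$, we use here that $A_{x_j}$ is not a multiple of $x_1$.

\emph{Elimination.} Eliminate the $u_j\notin I$ from $F$ by successive resultants with the $A_{u_j}$, treating the $f_k(x_i)$ as indeterminates. The result $G_1$ is a polynomial of degree at most $D^c$ in $x$, the $f_k(x_i)$, and the set $u_I$ of remaining $u_j$. Let $G\in\Qbar[u_I][[z]]$ be the norm of $G_1$ from $\mathcal O[u_I]$. By the Cayley--Hamilton theorem, $G$ is a combination of $F$ and the $A_y$, with coefficients in $\Qbar[u][[x]]$. Both $G$ and these coefficients have degree at most $D^c$ in $u$.

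We claim that $G\ne0$, and that its order in $z$ is at most $D^c$. Specialize $u_I$ to general constants, and restrict $z$ to a general line through the origin. Then $G$ becomes a product of at most $D^2$ values of $G_1$, taken along branches $\beta$ of the curve that the $A_{x_j}$ define over this line. Neither $S^*$ nor the leading coefficient of any $A_{u_j}$ vanishes on such a branch. For $l=3$ this is clear. For $l=2$ the surface $A_{x_j}=0$ is irreducible and finite over the $z$-plane, it contains $\xi$, and the $x_i\in I$ are algebraically independent on it. For $l=1$ each plane curve $A_{x_j}=0$ is irreducible and contains the point $(\xi_1,\xi_j)$, where $S\ne0$.

Up to powers of those leading coefficients, $G_1(\beta)$ is a product of sums $\sum\alpha_{ik}f_k(\beta_i)$ with algebraic $\alpha_{ik}$, in each of which some $\alpha_{1k}$ equals $1$. So $G_1(\beta)\ne0$ by (I), and Lemma~\ref{zero} bounds its order. This proves the claim.

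\emph{The auxiliary polynomial.} Let $\mu$ be the order of $G$ in $z$, and let $e$ be its degree in $u_I$. Choose an integer $R$ with $D+3\mu+11e<R\le D^c$, so large that $R$ also bounds the $u$-degrees of the coefficients above. Put $L=R^4$ and $T=R^5$.

Let $\mathcal P(T,L)$ be the space of polynomials of degree less than $T$ in $z$ and at most $L$ in $u_I$. Multiplication by $G$ modulo $(z)^T$ embeds $\mathcal P(T-\mu,L-e)$ in $\mathcal P(T,L)$. The codimension of the image is at most the fraction $3\mu/T+11e/L<R^{-3}$ of $\dim\mathcal P(T,L)$. The subspace $\mathcal P(L,L)$ accounts for a fraction at least $(L/T)^3=R^{-3}$. So some nonzero $Q\in\mathcal P(L,L)$ is a multiple of $G$ modulo $(z)^T$.

Let $\m=(x_1,x_2,x_3)$, and let $F_T$ be the truncation of $F$ modulo $\m^T$. We have shown that
\begin{equation}\label{congruence}
Q-UF_T-\sum_{y\notin I}U_yA_y\in\m^T
\end{equation}
has a solution with $0\ne Q\in\mathcal P(L,L)$, where $U$ and the $U_y$ have degree less than $T$ in $x$ and at most $2L$ in $u$. This is a linear system in at most $R^c$ unknowns, with coefficients of height at most $R^c$. By Cramer's rule it has a solution of height at most $R^c$ with $Q\ne0$.

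We have $Q(P)\ne0$. For $l=1$ or $3$, the polynomial $Q$ involves only variables in $I$, and its size is at most $D^\kappa$ once $\kappa$ is large. For $l=2$ the same is true of its resultant with $A_{x_j}$ with respect to $x_j$. That resultant is nonzero because $A_{x_j}$ is irreducible and does not divide $Q$.

\emph{The product formula.} Work in a number field containing all the coefficients. The places $w$ above the given embedding have total weight at least $1/d_0$. At each of them $F(P)=0$, so $|F_T(P)|_w\le c^T\max(1,|a|_w)|\xi|_w^T$. Since $A_y(P)=0$, (\ref{congruence}) gives
$$
|Q(P)|_w\le C_w\max(1,|a|_w)^{3L}|\xi|_w^T.
$$
At every other place we have $|Q(P)|_w\le C_w\max(1,|\xi|_w,|a|_w)^{2L}$. The weighted sum of the $\log C_w$ is at most $R^c$. The product formula now yields
$$
-\log|\xi|_v\le d_0\bigl(3H/R+R^c\bigr).
$$
Since $R\ge H^{\delta_0}$ and $R^c\le D^\kappa\ll H^{1/2}$, the lemma follows.
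\end{proof}

\end{document}
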